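\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mcg}{\mathrm{MCG}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title[]{Invariant measures for mapping class groups of minimal shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mapping class group of a shift consists of its flow equivalences, up to isotopy. We show that for every minimal shift this group preserves a probability measure on the simplex of invariant measures. We deduce that it is amenable whenever typical half-lines have polynomially many continuations.
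\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal A$ be a finite alphabet and $T$ the left shift on $\mathcal A^\Z$. Throughout, $\Sigma\subset\mathcal A^\Z$ is an infinite minimal shift. Its {\em suspension} $Y$ is the quotient of $\Sigma\times\R$ by $(x,t+1)\sim(Tx,t)$. It carries a free flow, written $p\mapsto p+t$, whose orbits are the {\em leaves}. We regard $\Sigma$ as a subset of $Y$ and call its points {\em sites}. A {\em segment} is a set of the form $p+[0,L)$. A {\em flow equivalence} is a homeomorphism of $Y$ that respects the orientation of the leaves, and the {\em mapping class group} $\mcg(\Sigma)$ is the group of their isotopy classes \cite{BC,SY}.

A flow equivalence $f$ sends a finite $T$-invariant measure $\nu$ to the $T$-invariant measure
\begin{equation}\label{eq:action}
  f_*\nu(U)=\int\big|U\cap f(x+[0,1))\big|\,d\nu(x),\qquad U\subset\Sigma.
\end{equation}
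This is an action of $\mcg(\Sigma)$, dual to its action on the coinvariants \cite[Section 4]{SY}. It need not preserve total mass. Normalizing, we get a continuous action $\nu\mapsto f\nu$ on the simplex $\cP(\Sigma)$ of invariant probability measures.

\begin{definition}
A Borel probability measure on $\cP(\Sigma)$ is {\em flow characteristic} if it is preserved by $\mcg(\Sigma)$.
\end{definition}

Automorphisms of $\Sigma$ act affinely on $\cP(\Sigma)$, so they fix the barycenter of such a measure. The barycenter is thus a characteristic measure in the sense of Frisch and Tamuz \cite{FT}, who proved that these exist in zero entropy; see \cite{CCKP} for later work. A flow characteristic measure clearly exists if $\Sigma$ has finitely many ergodic measures, since the group permutes them. In general there is no evident candidate. Flow equivalences change the lengths of words and the entropies of measures, so neither counting words nor maximizing entropy provides one. Our main result needs no assumption on complexity or entropy.

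\begin{theorem}\label{thm:main}
Every minimal shift admits a flow characteristic measure.
\end{theorem}

Every mapping class has a {\em local} representative, that is, one given by a rule of finite radius (see Section~\ref{sec:proofs}). Let $S$ be a finite family of local flow equivalences that is closed under inverses. Let $D(n)$ be the least integer such that products of at most $n$ elements of $S$ send segments of length $1$ to segments of length at most $D(n)$. We say that $S$ has {\em subexponential stretch} if $\frac1n\log D(n)\to0$. Theorem~\ref{thm:main} follows from the next two results.

\begin{theorem}\label{thm:subexp}
If $S$ has subexponential stretch then the group it generates preserves a probability measure on $\cP(\Sigma)$.
\end{theorem}

\begin{theorem}\label{thm:stretch}
If $S$ does not have subexponential stretch then $\Sigma$ is flow equivalent to the shift of a primitive substitution.
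\end{theorem}

Theorem~\ref{thm:stretch} is in the spirit of the results of Durand \cite{Du} and of Durand, Ormes and Petite \cite{DOP}, which detect substitutions through return words and self-induction. Most of our work goes into Theorem~\ref{thm:subexp}. As in Furstenberg's entropy theory \cite{Fu}, the absence of an invariant measure means that a random product of generators leaves a record of itself. We show that a leaf has room for this record only if it grows exponentially.

\subsection{Amenability of mapping class groups}
Boyle and Chuysurichay asked whether low complexity constrains the mapping class group, as it does the automorphism group \cite[Question 3.9]{BC}. Schmieding and Yang \cite{SY} showed that $\mcg(\Sigma)$ is finite-by-$\Z$ for primitive substitutions, and virtually abelian for minimal shifts of linear complexity whose coinvariants have no infinitesimals. We answer the question for a much larger class of minimal shifts.

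For $x\in\Sigma$, let $N_x^+(n)$ be the number of words $y[1,n]$, where $y$ ranges over the points of $\Sigma$ that coincide with $x$ on $(-\infty,0]$. Define $N_x^-(n)$ symmetrically. We say that $\Sigma$ has {\em polynomial branching} if, for every $\nu\in\cP(\Sigma)$ and $\nu$-almost every $x$, both functions are bounded by a polynomial in $n$. The polynomial may depend on $x$.

\begin{theorem}\label{thm:amenable}
If a minimal shift has polynomial branching then its mapping class group is amenable.
\end{theorem}

The hypothesis holds for all shifts of polynomial complexity. It also holds, whatever the complexity and the number of ergodic measures, when the points that belong to asymptotic pairs form a null set for every invariant measure. This includes all minimal shifts of finite topological rank \cite{EM}. Besides Theorems~\ref{thm:main} and~\ref{thm:stretch}, the proof uses two ideas from the study of automorphisms: the stabilizer of a uniquely extendable word is finite \cite{CK}, and slow growth provides a scale at which most words extend uniquely \cite{FT}.

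Polynomial branching implies zero entropy. Our argument does not reach all zero entropy shifts, and we do not know the answer to the following.

\begin{question}
Is the mapping class group of every minimal zero entropy shift amenable?
\end{question}

\section{Proofs}\label{sec:proofs}

The {\em symbol} of $x+t$, for $x\in\Sigma$ and $0\le t<1$, is the pair $(x(0),t)$. The {\em pattern} of a segment is the function that lists the symbols along it. Points $p,q\in Y$ {\em agree on} $J\subset\R$ if $p+t$ and $q+t$ have the same symbol for all $t\in J$. Write $f(p+t)=f(p)+\alpha_f(p,t)$. We call $f$ {\em local}, with radius $r\in\mathbb N$, if the following holds whenever $a\le0\le b$ and $p,q$ agree on $[a-r,b+r]$: the functions $\alpha_f(p,\cdot)$ and $\alpha_f(q,\cdot)$ coincide on $[a,b]$, and $f(p),f(q)$ agree on $[\alpha_f(p,a),\alpha_f(p,b)]$.

By the Parry--Sullivan theorem (\cite{PS}, \cite[Theorem 4.1]{BCE}), every flow equivalence is isotopic to one that is induced by a conjugacy between the return maps to two clopen sets, and is linear between returns. Such a map and its inverse are local, and products of local maps are local. We write $r$ for a radius common to the elements of $S$. Note that $D(n+m)\le D(n)D(m)$. For $x\in\Sigma$ we denote by $f\cdot x$ the last site at or before $f(x)$. Logarithms are to base $2$.

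The following proposition says that one cannot guess, from a bounded window, which generator was just applied.

\begin{proposition}\label{prop:guess}
Suppose that $S$ has subexponential stretch, and let $\delta=1/(32D(1))$. There is no locally constant map $\Lambda$ from $\Sigma$ to the subsets of $S$ such that, for all $x\in\Sigma$,
\[
  |\Lambda(x)|\le\delta|S|\qquad\text{and}\qquad|\{s\in S: s\notin\Lambda(s\cdot x)\}|\le\delta|S|.
\]
\end{proposition}

We assume that $\Lambda$ exists, and prove three lemmas under this assumption. We use the conditional Kolmogorov complexity $K(u|z)$. Fewer than $2^n$ strings $u$ have $K(u|z)<n$, and the chain rule
\[
  K(u,v|z)=K(u|z)+K(v|u,z)+O(\log K(u,v|z))
\]
holds \cite{LV}. The map $\Lambda$ and the local rules of $S$ are finite tables, and so our algorithms may use them.

Fix $x\in\Sigma$ and a large integer $k$. Let $\sigma=(s_1,\ldots,s_k)$ be uniform in $S^k$, and write $\sigma(i,j]=(s_{i+1},\ldots,s_j)$. For $0\le t\le k$, {\em row} $t$ is the set of sites on the leaf of $s_t\cdots s_1(x)$; we treat the rows as disjoint. Join each site $p$ of row $t$ to $p\pm1$, to $s_{t+1}\cdot p$ in row $t+1$, and to $s_t^{-1}\cdot p$ in row $t-1$. Let $d$ be the distance in this graph. A {\em vertical path} is a path of the form $p,\ s_{t+1}\cdot p,\ s_{t+2}\cdot(s_{t+1}\cdot p),\ldots$. For $p\le q$ in one row, $w[p,q)$ is the word read on the sites of $[p,q)$. All $o(k)$ terms below are uniform in $x$, $\sigma$ and the sites involved.

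The {\em view} of a site is the word of radius $R$ around it. Here $R$ is a constant, large compared to $r$, to $D(1)$, and to the window on which $\Lambda$ depends. The {\em record} of a path lists the views of its sites and the type of each step, including the element of $S$ that the step uses.

\begin{lemma}\label{lem:paths}
Let $p\le q$ lie in one row. Then $q-p\le D(k)\,d(p,q)$, and $w[p,q)$ can be computed from the record of any path from $p$ to $q$.
\end{lemma}
\begin{proof}
Transport the path to the row of $p$ by the homeomorphisms $s_t^{\pm1}$. Each edge becomes a segment of length at most $D(k)$, which gives the first claim.

For the second, suppose that the path visits a row above that of $p$. Take a maximal subpath in the highest row, and let $a,b$ be the sites just before and after it. They lie in the row below. The views along the subpath give the word between its ends, with margins. By locality this gives the word in the row below from a bounded distance of $a$ to a bounded distance of $b$. The views of $a$ and $b$ and the types of the two connecting steps supply the rest, again with margins. We can therefore compute the record of the horizontal path from $a$ to $b$, and substitute it for the subpath. Repeating this from above and from below leaves a path inside one row, whose record contains $w[p,q)$.
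\end{proof}

Since $D(k)=2^{o(k)}$, it takes $o(k)$ bits to locate a site relative to another site of its row at distance $O(k)$. We use this repeatedly.

By locality, the word on an interval of a row, together with the connecting element of $S$, determines the word on the image interval in an adjacent row, less a bounded number of sites at each end. Iterating, we obtain the {\em shadow} of the interval. We fix an integer $B$ large enough for the following to hold.
\begin{itemize}
\item The record of a path with $n\ge1$ steps takes at most $Bn$ bits, and $K(w[p,q))\le B\,d(p,q)$ for $p<q$.
\item Each of the two boundaries of a shadow moves by at most $B$ per row.
\item A path cannot change sides with respect to a vertical path, or to a boundary of a shadow, without coming within distance $B$ of it. A site of a shadow at distance more than $B$ from both boundaries has its view inside the shadow.
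\end{itemize}
We enlarge $B$ once more in the proof of Lemma~\ref{lem:cut}.

\begin{lemma}\label{lem:aware}
Let $a$ be a site of row $0$. With probability $1-o(1)$ the following holds, in which case we call $a$ {\em good}. Let $p<q$ lie in row $t$, let $w=w[p,q)$, and let $0\le n'\le n\le t$. If $d(a,p)\le10Bk$ and $d(p,q)\ge6Bn$ then
\[
  K\big(w\,|\,\sigma(t-n',t]\big)\ge K\big(w\,|\,\sigma(t-n,t]\big)+n-n'-o(k)-O(\log K(w)).
\]
\end{lemma}
\begin{proof}
Consider a step of a vertical path, from $y$ to $y'=s\cdot y$. Given the view of $y'$, encode the pair $(s,y)$ as follows. One bit tells whether $s\in\Lambda(y')$. Next comes the index of $s$ in $\Lambda(y')$ or in $S$, and then the index of $y$ among the at most $D(1)$ sites that $s$ sends to $y'$. If $\ell$ is the length of this code then, given the earlier steps,
\[
  \mathbb E[2^\ell]/|S|\le8D(1)\delta+8D(1)\delta=1/2 .
\]
By Markov's inequality, $j$ consecutive steps take more than $j(\log|S|-1)+\theta$ bits with probability at most $2^{-\theta}$.

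A site of row $i$ within distance $13Bk$ of $a$ lies at most $14BkD(k)$ places from the vertical path of $a$, and that path is determined up to row $i$ by $\sigma(0,i]$. So a union bound over $2^{o(k)}$ events applies. For a suitable $\theta=o(k)$, with probability $1-o(1)$, the above bound on the code length holds for all vertical paths that start within $13Bk$ of $a$. By counting we may also assume that
\begin{equation}\label{eq:random}
  K\big(\sigma(i,j]\,|\,\sigma(j,t]\big)\ge(j-i)\log|S|-\theta\qquad\text{for all }i\le j\le t .
\end{equation}

Now take $p,q,n,n'$ as in the statement, with $n\ge2$. Walking along row $t-n$ of the shadow of $[p,q)$, we find a site at distance $3Bn$ from $p$, and thus at least $3Bn$ from $q$. Its vertical path stays in the shadow up to row $t$, together with its views. From $w$ and $\sigma(t-n',t]$ compute the shadow in row $t-n'$, and locate the path there using $o(k)$ bits. Then decode the steps of the path backwards, extending the shadow by one row each time. This shows that
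\[
  K\big(\sigma(t-n,t-n']\,|\,w,\sigma(t-n',t]\big)\le(n-n')(\log|S|-1)+o(k).
\]
The claim follows from this, \eqref{eq:random} and the chain rule.
\end{proof}

The next lemma is the heart of the proof. It continues a cut from row $0$ to row $k$ so that neither side loses information.

\begin{lemma}\label{lem:cut}
Let $a$ be a good site. Let $(m_t)$ and $(m'_t)$ be vertical paths from row $0$ to row $k$ that pass to the left and to the right of $a$, at distance more than $10Bk$. Let $z$ be a string that contains $\sigma$ and the record of $m$, and let $z'$ contain $\sigma$ and the record of $m'$. For $p$ in row $t$ between the paths, set
\[
  G(p)=K\big(w[m_t,p)\,|\,z\big),\qquad H(p)=K\big(w[p,m'_t)\,|\,z'\big).
\]
Then row $k$ has a site $a^*$ with $d(a,a^*)\le Bk$, $G(a^*)=G(a)+o(k)$ and $H(a^*)=H(a)+o(k)$.
\end{lemma}
\begin{proof}
We first note three properties of sites $p,q$ within distance $4Bk$ of $a$.
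\begin{enumerate}
\item $|G(p)-G(q)|\le B\,d(p,q)+o(k)$, and likewise for $H$.
\item If $p\le q$ are in one row then $G(p)\le G(q)+o(k)$ and $H(p)\ge H(q)-o(k)$.
\item Let $F$ be $G$, $H$ or $G-H$. In a row that is $j$ rows away from $p$ there is a site $p'$ with $d(p,p')\le Bj$ and $F(p')=F(p)+o(k)$.
\end{enumerate}
For (1), apply Lemma~\ref{lem:paths} to the path that runs along $m$ to the row of $p$, then along that row to $p$, and then to $q$. For (2), delete letters from the end or the beginning of a word.

For (3), move from $p$ to the required row by vertical edges, adding a shift of $C_0$ places to the right after each one, and call the result $p^+$. Define $p^-$ in the same way, shifting to the left. If the constant $C_0$ is large, then by locality $z$ and the word from $m$ to $p^+$ determine the word from $m$ to a site at or beyond $p$, at distance $O(k)$ from $p$. Hence $G(p)\le G(p^+)+o(k)$. In the same way $G(p^-)\le G(p)+o(k)$, and the opposite inequalities hold for $H$. By induction on $j$, all sites of $[p^-,p^+]$ are within distance $Bj$ of $p$, provided that $B$ was chosen large in terms of $C_0$. By (1), $F$ changes by $o(k)$ between adjacent sites, and so (3) follows.

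Suppose that the lemma fails, by an error of at least a fixed multiple of $k$, along a sequence of instances with $k\to\infty$. Subtract constants so that $G(a)=H(a)=0$, and give a site of row $t$ the coordinates
\[
  \xi=(G-H)/k,\qquad\zeta=(G+H)/k,\qquad\tau=t/k .
\]
By (2), $|\Delta\zeta|\le|\Delta\xi|+o(1)$ within a row. With (1), this gives $|\Delta\zeta|\le|\Delta\xi|+4B|\Delta\tau|+o(1)$ on the ball of radius $3Bk$ around $a$. Pass to a subsequence along which the image of this ball in $\R^3$ converges in the Hausdorff metric. The limit is the graph of a Lipschitz function, which we extend to a Lipschitz function $\Phi$ on $\R^2$ with $|\partial_\xi\Phi|\le1$. Thus $\zeta=\Phi(\xi,\tau)+o(1)$ on the ball. We may also assume that the values of $\xi$ on the ball of radius $Bk$ converge to a set $J$. By (1), $J$ is an interval containing $0$. By (3), every point of $J\times[0,1]$ is approximated by sites within distance $2Bk$ of $a$.

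We claim that $\partial_\tau\Phi=0$ at each point $(\xi_0,\tau_0)\in J\times(0,1)$ at which $\Phi$ is differentiable. Suppose that $\beta=\partial_\tau\Phi\ne0$ there, and let $\alpha=\partial_\xi\Phi$. Set $c=|\beta|/(24B^2)$, fix an integer $M>4B^2/c$, and then fix a sufficiently small $\eps>0$. Let $p_0$ be a site approximating $(\xi_0,\tau_0)$, and let $t$ be its row. Given $p_i$ in row $t$, use (3) to move up $\lfloor\eps k\rfloor$ rows while keeping $H$ fixed, and then back to row $t$ while keeping $G$ fixed. Call the result $p_{i+1}$, and continue up to $p_{2^M}$. During an upward move both $\xi$ and $\zeta$ change by $\Delta G/k+o(1)$. By differentiability,
\[
  \big|(1-\alpha)\Delta G/k-\beta\eps\big|\le|\beta|\eps/10
\]
for small $\eps$ and large $k$. As $0\le1-\alpha\le2$, each $G(p_{i+1})-G(p_i)$ has the sign of $\beta$ and absolute value at least $|\beta|\eps k/3$. So by (2) the $p_i$ move monotonically along the row, and by (1) and (3),
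\[
  d(p_i,p_{i+1})\le2B\eps k,\qquad d(p_i,p_{i+j})\ge6Bjc\eps k .
\]

Let $n_j=\lfloor2^jc\eps k\rfloor$; we have $n_M\le t$ since $\eps$ is small. Let $K_j$ be the maximum of $K(w\,|\,\sigma(t-n_j,t])$ over the words $w$ between $p_i$ and $p_{i+2^j}$. Then $K_0\le2B^2\eps k+o(k)$. Applying Lemma~\ref{lem:aware} and cutting $w$ in two gives
\[
  K_{j+1}\le2K_j-(n_{j+1}-n_j)+o(k).
\]
(This summation over scales is modeled on the lower bound for priority encoding \cite{ABELS}.) Hence $K_M/2^M\le(2B^2-Mc/2)\eps k+o(k)<0$, which is absurd. This proves the claim.

If $J\neq\{0\}$, then Rademacher's theorem, Fubini's theorem and continuity give $\Phi(0,1)=\Phi(0,0)=0$. By (3) choose $a^*$ in row $k$ with $d(a,a^*)\le Bk$ and $\xi=o(1)$; then $\zeta=o(1)$ as well. If $J=\{0\}$, choose $a^*$ with $G(a^*)=o(k)$ instead; then $\xi=o(1)$ automatically. In both cases $G(a^*)$ and $H(a^*)$ are $o(k)$, a contradiction.
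\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:guess}]
Let $C=300B^2$ and $D_k=3BkD(k)$. Define the {\em size} of a word by
\[
  \|w\|=K(w)+\frac{k}{4\log D_k}\log|w| .
\]
A word of size $O(k)$ has length $2^{o(k)}$, so its subwords have size at most $\|w\|+o(k)$. Appending a letter changes the size by $o(k)$, and $\|uv\|\le\|u\|+\|v\|+o(k)$ whenever $\|u\|=O(k)$. A {\em tile} is an interval of sites whose word has size in $[Ck,5Ck]$. Tiles exist when $k$ is large. We will show that the total size of a finite sequence of consecutive tiles in row $0$ can be made to grow by a constant factor, in expectation, by row $k$.

Let $[a,b)$ be one of the tiles, with word $w$. Either $K(w)\ge Ck/2$ or $|w|\ge D_k^{2C}$, and in both cases Lemma~\ref{lem:paths} gives $d(a,b)\ge100Bk$. Let $m$ be the vertical path from the first site of the tile at distance $20Bk$ from $a$. It stays more than $10Bk$ away from $a$ and $b$. Let $z$ consist of $\sigma$ and the record of $m$, and write $w=w_Lw_R$, splitting at $m_0$.

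We choose, from left to right, a site $a^*$ of row $k$ for each endpoint $a$, with $d(a,a^*)\le Bk$. The word on $[a^*,b^*)$ then splits at $m_k$ as $w^*=w_L^*w_R^*$. If an endpoint is not good we follow its vertical path. At a good endpoint we use Lemma~\ref{lem:cut}, with the paths $m$ of the two adjacent tiles. The tile $[a,b)$ supplies the condition $(z,w_R)$ for the function $H$ at $a$, and the condition $(z,w_L^*)$ for the function $G$ at $b$. At the two outermost endpoints there is only one function to preserve, and property (3) in the proof of that lemma suffices.

Call the tile {\em successful} if $a$ and $b$ are good and $K(w|\sigma)\ge K(w)-o(k)$. By Lemma~\ref{lem:aware}, counting and the chain rule, this has probability $1-o(1)$. For a successful tile the chain rule gives
\[
  K(w_L^*,w_R^*\,|\,z)=K(w_L^*,w_R\,|\,z)+o(k)=K(w_L,w_R\,|\,z)+o(k).
\]
Adding $K(z|\sigma)$, we get $K(w_L^*,w_R^*,z\,|\,\sigma)\ge K(w)-o(k)$. The path $m$ and its views lie in the shadow of $[a^*,b^*)$. Therefore $w^*$, $\sigma$ and the position of $m_0$, which takes $o(k)$ bits, determine $w_L^*$, $w_R^*$ and $z$. So $K(w^*|\sigma)\ge K(w)-o(k)$. Lemma~\ref{lem:paths} gives $K(w^*)\le K(w)+3B^2k$, and shows that the ratio of $|w|$ and $|w^*|$ is between $1/D_k$ and $D_k$. Lemma~\ref{lem:aware}, with $n'=0$ and $n=k$, gives $K(w^*)\ge K(w^*|\sigma)+k-o(k)$. Altogether,
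\[
  \|w\|+k/2\le\|w^*\|\le6Ck .
\]

We now tile again in row $k$. Extend each successful interval $[a^*,b^*)$, except the last, up to the start of the next successful one, and let $v$ be the resulting word. As long as what remains of $v$ has size more than $5Ck$, cut off a prefix of size $2Ck+o(k)$. All the pieces are tiles. If there are at least six, their total size is at least $6Ck\ge\|w^*\|$. Otherwise $\|v\|=O(k)$, and their total size is at least $\|v\|-o(k)\ge\|w^*\|-o(k)$. We thus obtain consecutive tiles in row $k$, whose expected total size is at least
\[
  (1-o(1))\left(1+\frac1{15C}\right)
\]
times that in row $0$. Fix $k$ so large that this factor exceeds $1$.

Start from a single tile, of length $L$, and repeat the procedure $j$ times with independent choices of $\sigma$. The expected total size grows exponentially in $j$. However, the tiles lie in an interval of length at most $(L+2Bkj)D(kj)=2^{o(j)}$, and each has size at most $5Ck$. This is a contradiction.
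\end{proof}

It remains to see that a group without an invariant measure yields a map $\Lambda$.

\begin{proof}[Proof of Theorem~\ref{thm:subexp}]
Suppose that no probability measure on $\cP(\Sigma)$ is invariant. By the Hahn--Banach theorem there are continuous functions $h_s$ on $\cP(\Sigma)$ with
\[
  \frac1{|S|}\sum_{s\in S}\big(h_s(s\nu)-h_s(\nu)\big)>1\qquad\text{for all }\nu .
\]
We may take them to be polynomials in the measures of finitely many cylinders. For a segment $I$, let $h_s(I)$ be the value of this polynomial at the uniform distribution on the sites of $I$, and let $\bar h=\frac1{|S|}\sum_sh_s$. If these distributions converge to $\nu$ along segments $I$ of growing length, then $\nu\in\cP(\Sigma)$, and by \eqref{eq:action} those of $s(I)$ converge to $s\nu$. So by compactness, all long enough segments satisfy
\begin{equation}\label{eq:drift}
  \frac1{|S|}\sum_{s\in S}h_s(s(I))\ge\bar h(I)+\frac12 .
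\end{equation}

Let $\sigma=(s_1,\ldots,s_n)$ be uniform in $S^n$, and identify it with the map $s_n\cdots s_1$. For a long segment $J$, let $J_t=(s_n\cdots s_{t+1})^{-1}(J)$ and
\[
  Z(\sigma,J)=\sum_{t=1}^n\big(h_{s_t}(J_t)-\bar h(J_t)\big).
\]
For fixed $J$ the terms, read from $t=n$ down, are bounded martingale differences. Now fix $I$ instead and take $J=\sigma(I)$, so that $J_t=s_t\cdots s_1(I)$. Then $Z$ differs by a bounded amount from $\sum_t(h_{s_t}(J_t)-\bar h(J_{t-1}))$, and by \eqref{eq:drift} each of these terms has conditional mean at least $1/2$. By Azuma's inequality there is a $c>0$ such that, for large $n$ and all segments that are long enough in terms of $n$,
\[
  \mathbb P[Z(\sigma,J)\ge n/8]\le e^{-cn},\qquad\mathbb P[Z(\sigma,\sigma(I))\le n/4]\le e^{-cn}.
\]

Write $D=D(n)$, and let $L$ be large in terms of $n$. Let $\Lambda(y)$ be the set of $\sigma\in S^n$ such that $Z(\sigma,y+[0,b))\ge n/8$ for at least half of the integers $b\in(L,2L]$. This is locally constant in $y\in\Sigma$, and by Markov's inequality $\Lambda(y)$ has probability at most $2e^{-cn}$.

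Next fix $x\in\Sigma$ and let $y=\sigma\cdot x$. For each $b$ there is an integer $b'\in[L/2D,2DL]$ with $\sigma^{-1}(y+b)\in x+[b',b'+1)$, and each $b'$ arises from at most $D$ values of $b$. The segments $y+[0,b)$ and $\sigma(x+[0,b'))$ differ by at most $D$ at each end, so for large $L$ their values of $Z$ differ by less than $1$. The expected number of $b$ with $Z(\sigma,y+[0,b))<n/8$ is therefore at most $2D^2Le^{-cn}$. Hence $\sigma\notin\Lambda(\sigma\cdot x)$ with probability at most $4D^2e^{-cn}$.

Since $D(n)=2^{o(n)}$, both probabilities are less than $1/(32D)$ for large $n$. This contradicts Proposition~\ref{prop:guess}, applied to the family $S^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stretch}]
By submultiplicativity there is a $\lambda>1$ with $D(n)/\lambda^n\to\infty$. So there are arbitrarily large $n$ such that $D(n-j)\le\lambda^{-j}D(n)$ for all $0\le j\le n$. For such an $n$, choose $f=s_n\cdots s_1$, with identity factors allowed, and a segment $I$ of length $1$ whose image is longer than $D(n)-1$.

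Let $J_0$ be the $L$-neighborhood of $I$. Obtain $J_j$ from $J_{j-1}$ by removing a piece of length $r$ at each end and applying $s_j$. Choose $j_0$ with $2r\sum_{j\ge j_0}\lambda^{-j}<1/4$, and then $L$ so that the first $j_0$ removals miss the images of $I$. Neither choice depends on $n$. The pieces removed at step $j$ have final images of total length at most $2rD(n-j+1)\le2r\lambda^{-(j-1)}D(n)$. Thus $J_n$ has length at least $D(n)/2$ for large $n$.

Let $u$ be the word on the shortest interval of sites that covers $J_0$. It ranges over a finite set as $n$ varies. By locality, each occurrence of $u$ gives rise under $f$ to an occurrence of a fixed word $v$, read on the copy of $J_n$. For the same reason, the word that extends from one occurrence of $u$ through a later one determines the word between the corresponding copies of $v$.

By minimality $v$ contains $u$ when $n$ is large; mark one such occurrence. A {\em return word} is the word from the start of an occurrence of $u$ to the start of the next. For a return word $\omega$, the word between the two corresponding marked occurrences is a concatenation $\theta(\omega)$ of return words, and depends only on $\omega$. As $\Sigma$ has no periodic points, distinct occurrences of $v$ are far apart when $v$ is long. So for large $n$ each $\theta(\omega)$ contains every return word, and the substitution $\theta$ is primitive.

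Let $\Sigma_u$ be the shift of sequences of return words that occur in $\Sigma$. It is conjugate to the return map to the cylinder of $u$, and so is minimal and flow equivalent to $\Sigma$. We have $\theta(\Sigma_u)\subset\Sigma_u$. Hence $\Sigma_u$ contains the shift of $\theta$, and by minimality equals it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The shift of a primitive substitution is uniquely ergodic \cite{Qu}, and this property is preserved by flow equivalence. For such shifts there is nothing to prove. For all others, Theorems~\ref{thm:stretch} and~\ref{thm:subexp} show that every finitely generated subgroup of $\mcg(\Sigma)$ preserves a probability measure on $\cP(\Sigma)$. By compactness, so does the whole group.
\end{proof}

We turn to Theorem~\ref{thm:amenable}. A {\em wall} is a set $P\subset Y$ that meets every leaf with uniformly bounded gaps, and whose points all agree on $[-r,r]$. We identify $P$ with $P+t$ if the points of $P$ agree on the $r$-neighborhood of the interval between $0$ and $t$. Let $\cW$ be the set of equivalence classes. For $s\in S$, put $s[P]=[s(P)]$ whenever both $P$ and $s(P)$ are walls. By locality this is a well defined partial bijection of $\cW$, whose inverse is given by $s^{-1}$. Let $M$ be the self-adjoint operator on $\ell^2(\cW)$ that averages these partial bijections.

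\begin{lemma}\label{lem:walls}
Let $\rho$ be the spectral radius of the random walk on $\mcg(\Sigma)$ whose steps are uniform in $S$. Then $\|M\|\le\rho$.
\end{lemma}
\begin{proof}
A closed walk at $[P]$ gives a homeomorphism $g$ with $g(P)=P$, which is a product of generators and of time-$t$ maps of the flow. Its mapping class is the product of the generators. At each stage, the pattern between two points of the current wall determines the pattern between their images, since the margins that are needed are the same at all points of the wall. Hence $g$ induces a map on the finite set of patterns that occur between consecutive points of $P$.

This map determines $g$ on $P$, and so determines how $g$ permutes the leaves. For a minimal shift, a flow equivalence that fixes every leaf is isotopic to the identity \cite[Section 3]{SY}. Thus the closed walks at $[P]$ represent only a finite set $F$ of mapping classes, and $\langle M^n\delta_{[P]},\delta_{[P]}\rangle\le|F|\rho^n$. The spectral measure of every $\delta_{[P]}$ is therefore supported in $[-\rho,\rho]$.
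\end{proof}

A word $u$ of $\Sigma$ with $|u|>2r$ defines a class $\langle u\rangle\in\cW$: that of the wall $\{x+t: x[0,|u|)=u\}$, for any $r\le t<|u|-r$.

Fix $n$. By locality and compactness there is an integer $e$ with the following two properties, for every product $f$ of at most $n$ elements of $S$ and all $a\le0\le b$. If $p,q$ agree on the $(e-1)$-neighborhood of $[a,b]$, then $f(p),f(q)$ agree on the $(r+1)$-neighborhood of its image. If $f(p),f(q)$ agree on the image of $[a-e,b+e]$, less a unit at each end, then $p,q$ agree on $[a,b]$. Call a word $u$ with $|u|>4e$ {\em rigid} if, after $e$ letters are removed from each end, what remains has only one extension in $\Sigma$ by $2e$ letters on each side.

\begin{lemma}\label{lem:rigid}
Let $u$ be rigid, let $\sigma\in S^n$, and let $v$ be the word read on the image under $\sigma$ of a segment occupied by $u$. Then $v$ depends only on $u$ and $\sigma$, every occurrence of $v$ arises in this way, and $\sigma\langle u\rangle=\langle v\rangle$.
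\end{lemma}
\begin{proof}
An occurrence of $u$ determines $e$ more letters on each side, and so determines $v$ and its position. Conversely, an occurrence of $v$ determines its preimage on all but the outer $e$ letters of $u$, and hence on all of $u$. So $\sigma$ maps the wall at the center of $u$ onto a wall of the class $\langle v\rangle$. The intermediate images are walls by the choice of $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amenable}]
The mapping class group of a primitive substitution is finite-by-$\Z$ \cite[Theorem 1.1]{SY}. So by Theorem~\ref{thm:stretch} we may assume that every $S$ has subexponential stretch. By Kesten's theorem \cite{Ke} it suffices to show that $\rho=1$.

Let $\nu$ be the barycenter of a flow characteristic measure $\pi$. Fix $n$, let $D=D(n)$, and take $e$ as above. For $\sigma\in S^n$ and $\eta\in\cP(\Sigma)$ the mass of $\sigma_*\eta$ is at most $D$. Therefore
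\begin{equation}\label{eq:tempered}
  \sigma_*\nu\le D\int\sigma\eta\,d\pi(\eta)=D\nu .
\end{equation}
Choose $\gamma\ge1$, independent of $n$, such that each of the two bounds $N_x^\pm(j)\le j^\gamma$ holds for all $j\ge2$ on a set of $\nu$-measure at least $0.99$.

For a word $c$, let $N(c;i,j)$ be the number of its extensions in $\Sigma$ by $i$ letters on the left and $j$ on the right, and let $N(c;i)=N(c;i,i)$. Let $c^\circ$ be $c$ with $2e$ letters removed from each end. Choose $\ell_*$ large in terms of $n$, and then $L$ large in terms of $\ell_*$. Draw the length of $c$ uniformly from $(L,2L]$, and then $c$ itself according to $\nu$.

We first find a scale at which $c$ branches slowly. By compactness, the continuations of a long enough finite context are those of the infinite one. So with probability at least $0.97$ we have $N(c^\circ;\ell_*^2)\le\ell_*^{4\gamma}$. Let $\ell_j=(4D^2)^j\ell_*$ for $0\le j\le J$, where $J$ is maximal with $\ell_J\le\ell_*^2$. Let $\psi(c,\ell)=\min\{\log N(c;\ell),4\gamma\log\ell_*\}$. The differences $\psi(c^\circ,\ell_{j+1})-\psi(c,\ell_j)$ are non-negative. The laws of $c$ and $c^\circ$ differ by $O(e/L)$, so the sum of the expectations of these differences telescopes, and is at most $9\gamma J\log(4D^2)$. By the pigeonhole principle and Markov's inequality there is a scale $\ell=\ell_j$ such that, with probability at least $0.96$,
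\begin{equation}\label{eq:slow}
  N(c^\circ;4D^2\ell)\le\min\big\{(4D^2)^{900\gamma}N(c;\ell),\ \ell_*^{4\gamma}\big\}.
\end{equation}

Draw $i,j$ uniformly from $(\ell,2\ell]$, and let $u$ be uniform among the $N(c;i,j)$ extensions of $c$. Let $\mu$ be the law of the word $u$ with its marked subword $c$. Write $N_\pm=N(c;i\pm e,j\pm e)$. At least $2N_--N_+$ of the extensions are rigid, which is a proportion of at least $1-2\log(N_+/N_-)$. If \eqref{eq:slow} holds then, telescoping along diagonals, the average of $\log(N_+/N_-)$ over $i$ and $j$ is at most $16e\gamma\log\ell_*/\ell_*$. This is small. So with probability at least $1/2$, the bound \eqref{eq:slow} holds and $u$ is rigid. Call such pairs $(u,c)$ {\em typical}.

Define a second law $\mu'$ on marked words $(v,c')$ in the same way, but with the length of $c'$ uniform in $(0,3DL]$ and the two extension lengths uniform in $[0,3D\ell)$. Fix $\sigma\in S^n$ and a typical pair $(u,c)$. Let $v$ be as in Lemma~\ref{lem:rigid}, and mark in it the word $c'$ read on the image of $c$ less $e$ letters at each end. The lengths lie in the ranges that define $\mu'$. We make three observations.
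\begin{enumerate}
\item Each occurrence of $c$ yields an occurrence of $c'$, and at most $D$ yield the same one. So by \eqref{eq:tempered}, $\nu[c]\le D\,\sigma_*\nu[c']\le D^2\nu[c']$.
\item The preimage of an occurrence of $c'$ contains $c^\circ$ in a known position, and its extension by $4D^2\ell$ letters determines the extension of $c'$ by $3D\ell$ letters. So $N(c';3D\ell)\le N(c^\circ;4D^2\ell)$.
\item At most $D^4$ typical pairs lead to the same $(v,c')$. Indeed, by Lemma~\ref{lem:rigid} they can all be read in the preimage of a single occurrence of $v$, and each of the four endpoints has at most $D$ possible positions.
\end{enumerate}
By (1), (2) and \eqref{eq:slow}, $\mu(u,c)\le27D^5(4D^2)^{900\gamma}\mu'(v,c')$.

Let $p$ be the image in $\cW$, under $u\mapsto\langle u\rangle$, of the restriction of $\mu$ to typical pairs. Let $p'$ be the image of $\mu'$, omitting words that are too short. Both have mass at most $1$, and $p$ has mass at least $1/2$. By (3) and Lemma~\ref{lem:rigid}, every $\sigma\in S^n$ is defined on the support of $p$, and
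\[
  p(w)\le\kappa\,p'(\sigma w),\qquad\text{where }\kappa=27D^9(4D^2)^{900\gamma}.
\]
Lemma~\ref{lem:walls} now gives
\[
  \rho^n\ge\big\langle M^n\sqrt p,\sqrt{p'}\big\rangle=\frac1{|S|^n}\sum_{\sigma\in S^n}\sum_{w}\sqrt{p(w)\,p'(\sigma w)}\ge\frac1{2\sqrt\kappa}.
\]
Since $\gamma$ does not depend on $n$ and $D(n)=2^{o(n)}$, the right hand side is $2^{-o(n)}$. Hence $\rho=1$.
\end{proof}

\end{document}
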